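\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}

\title[Pseudoconvex domains without Stein neighborhoods]{Smooth pseudoconvex domains without Stein neighborhoods in compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32T20, Secondary 32D10, 32E20, 32E40.}
\keywords{Stein neighborhood, Nebenh\"ulle, worm domain, complex projective space, totally real submanifold}

\begin{document}

\begin{abstract}
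A proper pseudoconvex domain in $\CP^n$ is Stein. We show that its closure need not have any Stein neighborhood, even if the boundary is $C^\infty$ and $n=2$. More generally, every compact connected complex manifold $X$ of dimension at least two contains a smoothly bounded Stein domain, strictly pseudoconvex outside a single annulus, whose closure has no locally pseudoconvex neighborhood other than $X$. The closure carries a strictly plurisubharmonic function, yet all holomorphic functions near it are constant.
\end{abstract}
\maketitle

\section{Introduction}

Much of the function theory of a pseudoconvex domain depends on the neighborhoods of its closure. A strictly pseudoconvex domain in $\C^n$ can be approximated from the outside by Stein domains, and so can a bounded pseudoconvex domain with real analytic boundary \cite{DF2, DF3}. The worm domain of Diederich and Forn{\ae}ss \cite{DF1} shows that this fails for $C^\infty$ boundaries. All pseudoconvex neighborhoods of its closure contain a fixed larger open set, that is, its \emph{Nebenh\"ulle} is nontrivial.

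In a compact manifold one has to ask whether there is any Stein neighborhood at all. The basic case is $\CP^n$, where every proper locally pseudoconvex domain $\Omega$ is Stein by the theorem of Fujita and Takeuchi \cite{Fujita, Takeuchi}. If the closure of every such $\Omega$ with smooth boundary had a Stein neighborhood, several well-known problems would reduce to classical theorems on Stein manifolds. Among them are the existence of strictly plurisubharmonic functions near $\partial\Omega$ \cite{OS, Sibony}, the Sobolev estimates for $\overline\partial$ \cite[Problem 1]{Shaw}, and the Liouville theorem on the complement \cite[Conjecture 2]{CS}.

The known examples leave this possibility open. There are strictly pseudoconvex domains in $\CP^2$ that meet every algebraic curve (see \cite{Nemirovski}), but their closures have Stein neighborhoods. Diederich and Ohsawa \cite{DO} found a locally hyperconvex domain in $\CP^5$ that is not hyperconvex. Its closure has no Stein neighborhood by \cite{Vajaitu}, but its boundary cannot be $C^2$ by \cite{OS}. Smooth examples exist in certain other manifolds, such as Ohsawa's Stein domain with Levi-flat boundary \cite{Ohsawa}. There the closure does not even carry a strictly plurisubharmonic function.

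In this paper we answer the question negatively for $\CP^n$, for all $n\geq2$. In fact the ambient manifold can be arbitrary. We state the main result in terms of Riemann domains (see Section \ref{sect:riemann}), so that it also covers many-sheeted envelopes.

\begin{theorem}\label{thm:main}
Let $X$ be a compact connected complex manifold of dimension $n\geq 2$. There is a domain $\Omega\subset X$ with $C^\infty$ boundary that has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The boundary $\partial\Omega$ is pseudoconvex, and it is strictly pseudoconvex outside one closed holomorphic annulus.
\item There is a smooth strictly plurisubharmonic function on a neighborhood of $\overline\Omega$. In particular, $\Omega$ is Stein.
\item If $\pi\colon R\to X$ is a locally pseudoconvex Riemann domain, then every holomorphic section of $\pi$ over a connected neighborhood of $\overline\Omega$ extends to a holomorphic section over $X$.
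\end{enumerate}
\end{theorem}

Property (iii) says that the Nebenh\"ulle of $\Omega$ is as large as it can be. It has the following consequences.

\begin{theorem}\label{thm:nbhd}
Let $\Omega\subset X$ be as in Theorem \ref{thm:main}. The only locally pseudoconvex open subset of $X$ containing $\overline\Omega$ is $X$. In particular, $\overline\Omega$ has no Stein neighborhood. On any connected neighborhood of $\overline\Omega$, every holomorphic function is constant and every meromorphic function extends to $X$.
\end{theorem}

Neither the restriction $n\geq2$ nor the presence of weakly pseudoconvex points can be avoided. Open Riemann surfaces are Stein, and a strictly pseudoconvex Stein domain stays Stein after a small enlargement. Note also that (ii) is the hypothesis of Kohn's global regularity theorem \cite{Kohn}. Thus our domains are not counterexamples to the problems listed above. They show that these problems cannot be reduced to a Stein neighborhood, and that Kohn's hypothesis is strictly weaker than the existence of one.

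The construction starts from a small worm $W\subset X$. Holomorphic functions near $\overline W$ extend to an open set that sticks out of $\overline W$. In this set we place the ends of two totally real cylinders, which are swept out by tori and force a further extension to a polydisk of fixed size. We repeat this until $X$ is covered. The cylinders cross each other, but in general position their union has thin strictly pseudoconvex neighborhoods. The domain $\Omega$ consists of $W$, such a neighborhood, and finitely many $1$-handles that make the extension single-valued. Continuation along a family of circles or tori is a form of the classical continuity principle; see \cite[Section 4]{Preda} for a recent use of a totally real cylinder to obstruct small Stein neighborhoods.

The topology of our domains is complicated, which suggests the following question.

\begin{question}
Can a neighborhood of the closed worm domain be embedded holomorphically in $\CP^2$ so that the image of the closed worm has no Stein neighborhood?
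\end{question}

\section{Preliminaries}

We write $\Delta_a\subset\C$ for the open disk of radius $a$ centered at $0$, and $\Delta_a^n\subset\C^n$ for the corresponding polydisk.

\subsection{Riemann domains}\label{sect:riemann}
A \emph{Riemann domain} over $X$ is a Hausdorff complex manifold $R$ with a local biholomorphism $\pi\colon R\to X$. Two sections of $\pi$ over a connected set coincide as soon as they agree at one point. We call $R$ \emph{locally pseudoconvex} if every point of $X$ has a neighborhood $U$ such that all components of $\pi^{-1}(U)$ are Stein. By the theorem of Oka and Docquier--Grauert \cite{DG}, this then holds for every Stein open set $U\subset X$.

\begin{remark}\label{rem:sections}
Inside a Stein coordinate chart $U$, extension theorems for functions apply to sections of a locally pseudoconvex $R$. Indeed, suppose that the given sections take values in one component $R'$ of $\pi^{-1}(U)$. Embed $R'$ as a closed submanifold of some $\C^N$. If the $N$ coordinate functions of a section extend to a connected open subset of $U$, then by the identity theorem the extended map takes values in $R'$ and is again a section.
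\end{remark}

\subsection{The worm domain}
We recall the example of \cite{DF1}, in any dimension $n\geq2$. Write $z=(z_1,z_2,z'')\in\C\times\C^*\times\C^{n-2}$ and $t=\log|z_2|^2$. Fix a smooth convex function $\eta\geq0$ on $\R$ whose zero set is $[0,2\pi]$, and put
\[
r:=|z_1-e^{it}|^2+|z''|^2+\eta(t)-1,\qquad W:=\{r<0\}.
\]
This is a bounded domain. Its boundary is smooth, because $\eta'\neq0$ where $\eta=1$. The boundary contains the annulus
\[
A:=\{z_1=0,\ z''=0,\ 0\leq t\leq 2\pi\}.
\]
We also use the domains
\[
Q:=\{|z_1-1|^2+|z''|^2<1,\ 0<t<2\pi\},\qquad Q^-:=Q\cap W\cap\{t<\pi\}.
\]
The set $Q^-$ is connected, since its fibers over the annulus $\{0<t<\pi\}$ are nonempty and convex.

\begin{lemma}[cf. \cite{DF1}]\label{lem:worm}
The boundary $\partial W$ is pseudoconvex, and strictly pseudoconvex outside $A$. If $f$ is holomorphic near $\overline W$, then $f|_{Q^-}$ extends holomorphically to $Q$.
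\end{lemma}

\begin{proof}
Choose a local branch $\zeta=t+i\theta$ of $\log z_2^2$ and let $h=e^{-i\zeta/2}$. Then
\[
e^\theta r=|z_1h|^2+|z''h|^2-2\operatorname{Re}(z_1h^2)+e^\theta\eta(t).
\]
The Levi form of this function on a $(1,0)$-vector $v$ is
\[
|d(z_1h)(v)|^2+|d(z''h)(v)|^2+\tfrac14e^\theta(\eta''+\eta)\,|d\zeta(v)|^2\geq0 .
\]
Suppose that it vanishes on a nonzero complex tangent vector $v$ of $\partial W$. Then $d\zeta(v)\neq0$, so $\eta=\eta'=0$ at the point in question. Tangency now reads $0=d(z_1h^2)(v)=z_1h\,dh(v)$. Hence $z_1=0$, and $r=0$ gives $z''=0$. So the point lies in $A$.

For the second assertion let $\mathcal A=\{z_2\mid 0<t<2\pi\}$. Over both boundary circles of $\mathcal A$, the fiber of $W$ is the ball $\{|z_1-1|^2+|z''|^2<1\}$. Therefore
\[
F(z):=\frac1{2\pi i}\int_{\partial\mathcal A}\frac{f(z_1,\xi,z'')}{\xi-z_2}\,d\xi
\]
is holomorphic on $Q$. As $f$ is holomorphic near $A$, Cauchy's formula gives $F=f$ when $(z_1,z'')$ is small. Such points form a nonempty open subset of $Q^-$, so $F=f$ on $Q^-$.
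\end{proof}

\subsection{Unions of totally real manifolds}
Two transversal totally real $n$-planes in $\C^n$ can be brought by a complex linear map to the form $\R^n$ and $(S+iI)\R^n$, where $S$ is a real matrix. We call the pair \emph{good} if $S$ has no purely imaginary eigenvalue of modulus greater than one. Weinstock \cite{Weinstock} proved that the union of a good pair is locally polynomially convex. Shafikov and Sukhov \cite[Theorem 4.2]{SS} extended this to manifolds: if two smooth totally real submanifolds meet at a point where their tangent planes form a good pair, then their union meets every small closed ball around that point in a polynomially convex set.

A compact set $K\subset X$ will be called \emph{admissible} if, apart from finitely many isolated points, it is a finite union of compact smooth totally real $n$-manifolds with boundary that meet only in finitely many interior double points, with a good pair of tangent planes at each of them. The next lemma is proved by a standard patching argument (cf. \cite{HW}).

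\begin{lemma}\label{lem:admissible}
An admissible set $K$ has arbitrarily small open neighborhoods $\Omega'$ with smooth strictly pseudoconvex boundary, such that there is a smooth strictly plurisubharmonic function near $\overline{\Omega'}$.
\end{lemma}

\begin{proof}
Away from the double points there is a smooth strictly plurisubharmonic function $g\geq0$ near $K$ with zero set $K$. For $g$ one takes the squared distance to slightly larger totally real manifolds (or to the isolated points), plus a smooth nonnegative function that vanishes exactly on $K$ and is flat there.

Near a double point $p$, choose coordinates centered at $p$ such that $K_p:=K\cap\{|z|\leq3\}$ is polynomially convex and contains no other double point, no boundary point and no isolated point. There is a smooth plurisubharmonic function $\varphi_p\geq0$ on $\C^n$ with zero set $K_p$ \cite[Theorem 1.3.8]{Stout}. It vanishes to second order on $K_p$, so after multiplying it by a small constant we have $\varphi_p\leq g$ near $K\cap\{1\leq|z|\leq2\}$. Let $\beta\geq0$ be smooth, positive on $\{|z|\leq1\}$, supported in $\{|z|<2\}$, and so small that $g-\beta$ is plurisubharmonic near $K\cap\{1\leq|z|\leq2\}$. Define
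\[
\varphi:=\varphi_p\ \text{ on }\{|z|\leq1\},\qquad
\varphi:=\max(\varphi_p,\,g-\beta)\ \text{ on }\{1\leq|z|\leq2\}
\]
at each double point, and $\varphi:=g$ elsewhere. Close to $K$, the maximum equals $\varphi_p$ near $|z|=1$ and equals $g$ near $|z|=2$. So $\varphi\geq0$ is continuous and plurisubharmonic near $K$, with zero set $K$.

Next take a smooth function $u_0$ that is strictly plurisubharmonic on a neighborhood $O$ of the double points. Take a smooth $\chi\geq0$ that vanishes near these points and is positive on $K\setminus O$. At points of $K$, the Levi form of $\chi g$ is $\chi$ times that of $g$. Hence
\begin{equation}\label{eq:strict}
u:=u_0+C\chi g
\end{equation}
is strictly plurisubharmonic near $K$ for large $C$.

Let $N$ be a small neighborhood of $K$, and choose $c>0$ with $\varphi\geq3c$ on $\partial N$. For small $\varepsilon>0$, Richberg's theorem \cite{Richberg} applied to $\varphi+\varepsilon u$ gives a smooth strictly plurisubharmonic $\psi$ with $|\psi-\varphi|<c$ on $\overline N$. Take $\Omega'=N\cap\{\psi<c'\}$ for a regular value $c'\in(c,2c)$.
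\end{proof}

\begin{lemma}\label{lem:generic}
Let $K\subset X$ be admissible, let $U\subset X$ be a chart identified with an open subset of $\C^n$, and let $M\subset\C^n$ be a compact smooth totally real $n$-manifold with boundary. Then $K\cup\Phi(M)$ is admissible for almost every complex affine automorphism $\Phi$ with $\Phi(M)\subset U$.
\end{lemma}

\begin{proof}
By Sard's theorem, for almost every $\Phi$ the set $\Phi(M)$ misses the double points, boundary points and isolated points of $K$, and $\Phi(\partial M)$ misses $K$.

Let $\mathcal G$ be the manifold of totally real $n$-planes in $\C^n$. Let $\mathcal B\subset\mathcal G$ consist of the planes that do not form a good pair with $\R^n$. Such a plane is either not transversal to $\R^n$, or it equals $(S+iI)\R^n$ where two eigenvalues of $S$ add up to zero, so that $\det(S\otimes I+I\otimes S)=0$. Thus $\mathcal B$ lies in a finite union of submanifolds of positive codimension.

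Cover the $n$-dimensional smooth part of $K\cap U$ by countably many open pieces $K'$ on which there is a smooth map $G\colon K'\to GL(n,\C)$ with $G(y)T_yK=\R^n$. The affine group acts transitively on $\C^n\times\mathcal G$. Hence the map
\[
(\Phi,x,y)\longmapsto\bigl(\Phi(x)-y,\ G(y)\,\Phi_*T_xM\bigr)\in\C^n\times\mathcal G,
\qquad x\in M\setminus\partial M,\ y\in K',
\]
is a submersion. The preimage of $\{0\}\times\mathcal B$ has codimension at least $2n+1$, while $(x,y)$ ranges over a manifold of dimension $2n$. So its projection to the affine group has measure zero. For all remaining $\Phi$, every intersection point of $\Phi(M)$ and $K$ has a good pair of tangent planes. These points are isolated, hence finite in number.
\end{proof}

\subsection{Attaching $1$-handles}
We use the simplest case of Eliashberg's handle attachment \cite{Eliashberg}; see also \cite{FK} and \cite[Chapter 8]{CE}. Fix a hermitian metric on $X$.

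\begin{proposition}\label{prop:handle}
Let $D\subset X$ be an open set with smooth boundary. Let $c$ be a smooth embedded compact arc that meets $\overline D$ only in its two endpoints. Assume that at these points $\partial D$ is strictly pseudoconvex and $c$ is normal to $\partial D$. Then for every sufficiently small neighborhood $U$ of $c$ there is an open set $D'\supset D\cup c$ with smooth boundary, which coincides with $D$ outside a compact subset of $U$ and is strictly pseudoconvex at every point of $\partial D'\cap U$.
\end{proposition}

The construction takes place inside $U$, so nothing is required of $\partial D$ elsewhere. A strictly plurisubharmonic function near $\overline D$ yields one near $\overline D\cup c$, by formula \eqref{eq:strict} with $g$ the squared distance to $c$. If $U$ is small, this function is strictly plurisubharmonic near $\overline{D'}$.

\section{Extension along families of tori}

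In this section we construct a totally real manifold that forces holomorphic extension from an arbitrarily small polydisk to one of fixed size (Proposition \ref{prop:extension}).

Fix $0<\delta<1$ and put $\rho(\tau):=\delta/2+(3-\delta/2)\tau$ for $\tau\in[0,1]$. Let $k\in\{1,2\}$, and let $\gamma\colon[0,1]\to\C$ be a smooth immersion with $|\gamma(0)|<\delta$. Define
\[
M(k,\gamma):=\bigcup_{0\leq\tau\leq1}\{z\in\C^n\mid z_k=\gamma(\tau),\ |z_j|=\rho(\tau)\text{ for all }j\neq k\}.
\]
Since $\rho'>0$, this is a connected embedded $n$-manifold with boundary, even if $\gamma$ is not injective. It is totally real, because its tangent space is spanned by the vectors $iz_je_j$, $j\neq k$, and a vector whose $k$-th component is $\gamma'(\tau)\neq0$. The torus corresponding to $\tau=0$ lies in $\Delta_\delta^n$. We call it the \emph{initial torus}.

\begin{lemma}\label{lem:tori}
Let $F$ be holomorphic on $\Delta_\delta^n$ and let $f$ be holomorphic near $M(k,\gamma)$, with $f=F$ near the initial torus. Write $F=\sum_\alpha a_\alpha(z_k)\,z'^\alpha$, where $z'=(z_j)_{j\neq k}$. Suppose that all $a_\alpha$ extend holomorphically to a disk $\Delta_a$, $a\geq\delta$, that contains the image of $\gamma$. Then there are $C,\varepsilon>0$ such that
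\[
|a_\alpha(\xi)|\leq C\rho(\tau)^{-|\alpha|}\qquad\text{for all }\alpha,\ \tau\in[0,1],\ |\xi-\gamma(\tau)|<\varepsilon .
\]
\end{lemma}

\begin{proof}
Choose $\varepsilon<\delta/2$ so small that the disks $D_\tau:=\{|\xi-\gamma(\tau)|<\varepsilon\}$ lie in $\Delta_a$, and that $f$ is holomorphic and bounded by a constant $C$ on all the sets
\[
E_\tau:=\{z\mid z_k\in D_\tau,\ \bigl||z_j|-\rho(\tau)\bigr|<\varepsilon\text{ for all }j\neq k\}.
\]
Let $b_{\alpha,\tau}\in\mathcal O(D_\tau)$ be the coefficient of $z'^\alpha$ in the Laurent expansion of $f$ on $E_\tau$. By Cauchy's inequality, $|b_{\alpha,\tau}|\leq C\rho(\tau)^{-|\alpha|}$.

If $\tau'$ is close to $\tau$, then $b_{\alpha,\tau}=b_{\alpha,\tau'}$ on the nonempty set $D_\tau\cap D_{\tau'}$, since both can be computed on the same torus. By the identity theorem, the set of $\tau$ for which $b_{\alpha,\tau}=a_\alpha$ on $D_\tau$ is open and closed. It contains $0$, so it is all of $[0,1]$.
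\end{proof}

We now choose two paths. Let $\gamma_2(\tau):=(1-\tau)\delta/4$. Let $\gamma_1$ be a smooth immersed path in $\overline{\Delta_2}$ that starts at $0$ and runs through the whole circle $\partial\Delta_2$ during the time when $\rho(\tau)\geq2$. Put
\[
M_\delta:=M(1,\gamma_1)\cup M(2,\gamma_2)\subset\overline{\Delta_3^n}.
\]
We have $|z_2|\geq\delta/2$ on the first piece and $|z_2|\leq\delta/4$ on the second. So the union is disjoint, and $M_\delta$ is a compact totally real manifold with boundary. Let $T_\delta\subset\Delta_\delta^n$ be the union of its two initial tori.

\begin{proposition}\label{prop:extension}
Let $F$ be holomorphic on $\Delta_\delta^n$. If $F$ agrees near $T_\delta$ with a function holomorphic near $M_\delta$, then $F$ extends holomorphically to $\Delta_2^n$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:tori} to $M(2,\gamma_2)$ with $a=\delta$. Since $\gamma_2(1)=0$ and $\rho(1)=3$, the Taylor series of $F$ at the origin converges on the polydisk
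\[
\{|z_2|<\varepsilon,\ |z_j|<3\text{ for all }j\neq2\}
\]
for some $\varepsilon>0$. Therefore, in the expansion $F=\sum_\alpha a_\alpha(z_1)\,z'^\alpha$ with $z'=(z_2,\dots,z_n)$, every $a_\alpha$ extends holomorphically to $\Delta_3$.

We can thus apply Lemma \ref{lem:tori} to $M(1,\gamma_1)$ with $a=3$. It gives $|a_\alpha|\leq C\,2^{-|\alpha|}$ on $\partial\Delta_2$. By the maximum principle the same bound holds on $\Delta_2$, so the series converges locally uniformly on $\Delta_2^n$.
\end{proof}

\begin{remark}\label{rem:apply}
By Remark \ref{rem:sections}, the extension statements of Lemma \ref{lem:worm} and Proposition \ref{prop:extension} hold for sections of a locally pseudoconvex Riemann domain, provided that the sets involved lie in one Stein chart. The sections do take values in a single component over the chart, because $\overline W$ is connected and each component of $M_\delta$ contains an initial torus.
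\end{remark}

\section{Proof of Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First we place the worm. Choose $r_0$ such that the ball $B:=\{|z|<r_0\}$ contains $\overline W\cup\overline Q$, and identify a chart of $X$ with $\{|z|<2r_0\}$. The point $p=(1,e^{\pi/2},0)$ lies in $Q$ and has $t=\pi$. The segment
\[
\ell:=\{(x,e^{\pi/2},0)\mid x\geq1\}\cap\overline B
\]
joins $p$ to $\partial B$ and misses $\overline W$. Hence $L:=(X\setminus B)\cup\ell$ is a compact connected subset of $X\setminus\overline W$ that meets $Q$.

Cover $L$ by finitely many open geodesic balls $B_1,\dots,B_m$ centered on $L$. We take them strongly convex, so that their pairwise intersections are connected. We also take them so small that each $B_j$ lies in a chart $U_j\subset X\setminus\overline W$, identified with $\Delta_5^n$, in which $\overline{B_j}\subset\Delta_1^n$. Put $B_0:=Q$. Since $L$ is connected and meets $Q$, we can number the balls so that each $B_j$ with $j\geq1$ meets $B_{\nu(j)}$ for some $\nu(j)<j$.

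Next we place the cylinders. For $j\geq1$ choose $q_j\in B_j\cap B_{\nu(j)}$ and a small $\delta_j>0$. In the chart $U_j$, the translation $\Phi_j$ by $q_j$ then satisfies
\begin{equation}\label{eq:position}
\Phi_j\bigl(\overline{\Delta^n_{\delta_j}}\bigr)\subset B_j\cap B_{\nu(j)},\qquad
\overline{B_j}\subset\Phi_j(\Delta_2^n),\qquad
\Phi_j\bigl(\overline{\Delta_3^n}\bigr)\subset U_j .
\end{equation}
These are open conditions on the affine map $\Phi_j$. Using Lemma \ref{lem:generic}, we perturb $\Phi_1,\dots,\Phi_m$ in turn, keeping \eqref{eq:position}, so that the union of the manifolds $M_j:=\Phi_j(M_{\delta_j})$ is admissible. Write $T_j:=\Phi_j(T_{\delta_j})$. Whenever $1\leq j<k\leq m$ and $B_j\cap B_k\neq\emptyset$, choose a point $p_{jk}=p_{kj}\in B_j\cap B_k$. The union $K$ of all $M_j$ and all $p_{jk}$ is admissible and disjoint from $\overline W$.

By Lemma \ref{lem:admissible}, $K$ has a smoothly bounded strictly pseudoconvex neighborhood $\Omega'\Subset X\setminus\overline W$ with a strictly plurisubharmonic function near its closure. Let $D:=W\cup\Omega'$. Using $|z|^2$ near $\overline W$, we get a strictly plurisubharmonic function near $\overline D$.

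Now we attach the handles. Fix a point $p_0\in Q^-$, and define subsets $S_j\subset D\cap B_j$ by
\[
S_0:=\{p_0\}\cup\bigcup_{\nu(k)=0}T_k,\qquad
S_j:=T_j\cup\bigcup_{\nu(k)=j}T_k\cup\bigcup_k\{p_{jk}\}\quad(j\geq1).
\]
Each $S_j$ is a finite union of points and connected tori. Join these pieces by finitely many smooth paths in $B_j$. The paths miss $A$, because no $B_j$ meets $A$. Since $\dim_\R X\geq4$, a small perturbation makes their parts outside $D$ into finitely many disjoint embedded arcs, which meet $\overline D$ only at their endpoints and are normal to $\partial D$ there. Apply Proposition \ref{prop:handle} to each arc, with small disjoint neighborhoods. Let $\Omega$ be the component of the resulting open set that contains $W$.

Since $T_j\subset S_j\cap S_{\nu(j)}$, induction on $j$ shows that $\Omega$ contains all $S_j$ and all the paths. It also contains each $M_j$, because each component of $M_j$ meets $T_j$. Moreover,
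\begin{equation}\label{eq:component}
S_j\text{ lies in a single component }N_j\text{ of }\Omega\cap B_j\qquad(0\leq j\leq m).
\end{equation}
Property (i) follows from Lemma \ref{lem:worm} and Proposition \ref{prop:handle}. The comment after that proposition gives a strictly plurisubharmonic function near $\overline\Omega$. A relatively compact locally pseudoconvex domain in a manifold carrying such a function is Stein \cite{Elencwajg}, so (ii) holds.

It remains to prove (iii). Let $\sigma$ be a holomorphic section of $\pi$ over a connected neighborhood of $\overline\Omega$. We claim that for each $j=0,\dots,m$ there is a holomorphic section $\sigma_j$ over $B_j$ with
\begin{equation}\label{eq:agree}
\sigma_j=\sigma\quad\text{on }N_j .
\end{equation}
By Lemma \ref{lem:worm} and Remark \ref{rem:apply}, $\sigma|_{Q^-}$ extends to a section $\sigma_0$ over $B_0=Q$. It agrees with $\sigma$ at $p_0$, hence on $N_0$.

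Let $j\geq1$, and assume the claim for all smaller indices. By \eqref{eq:position}, the section $\sigma_{\nu(j)}$ is defined on $\Phi_j(\Delta^n_{\delta_j})$. It agrees with $\sigma$ near $T_j$, because $T_j\subset N_{\nu(j)}$ by \eqref{eq:component}. Also, $\sigma$ is defined near $M_j$. By Proposition \ref{prop:extension} and Remark \ref{rem:apply}, the restriction of $\sigma_{\nu(j)}$ to $\Phi_j(\Delta^n_{\delta_j})$ extends to a section over $\Phi_j(\Delta_2^n)$. Let $\sigma_j$ be the restriction of this extension to $B_j$. It agrees with $\sigma$ on $T_j\subset N_j$, hence on all of $N_j$. This proves \eqref{eq:agree}.

If $j,k\geq1$ are distinct and $B_j\cap B_k\neq\emptyset$, then $\sigma_j$ and $\sigma_k$ both agree with $\sigma$ at $p_{jk}$. As $B_j\cap B_k$ is connected, they coincide on it. Thus $\sigma_1,\dots,\sigma_m$ define a section $\sigma'$ over the connected open set $G:=B_1\cup\dots\cup B_m$, which contains $X\setminus B$.

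By the Hartogs extension theorem and Remark \ref{rem:sections}, the restriction of $\sigma'$ to a thin spherical shell around $\partial B$ extends over $B$. Together with $\sigma'|_{X\setminus B}$, this gives a section $\widetilde\sigma$ over $X$. It equals $\sigma'$ on $G$, because $G$ is connected. Hence it equals $\sigma$ on $N_1$, and therefore on the whole connected domain of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nbhd}]
Let $U\supset\overline\Omega$ be a locally pseudoconvex open set. The inclusion $U\to X$ is a locally pseudoconvex Riemann domain with an obvious section near $\overline\Omega$. By (iii) it has a section over $X$, so $U=X$. A Stein open subset of $X$ is locally pseudoconvex and different from $X$, so it cannot contain $\overline\Omega$.

Let $f$ be meromorphic on a connected neighborhood of $\overline\Omega$. Its germs define a section of the \'etale space of the sheaf of meromorphic functions on $X$. Let $R$ be the component of this space that contains the section. Over a coordinate ball, each component of $R$ is the domain of existence of a meromorphic germ over that ball. Such a domain is Stein by the theorems of Levi and Oka (see \cite{JP}). So $R$ is locally pseudoconvex, and by (iii) the function $f$ extends meromorphically to $X$.

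If $f$ is holomorphic, the same argument with the sheaf of holomorphic functions extends it holomorphically to the compact manifold $X$. Hence $f$ is constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS} J. Cao and M.-C. Shaw, \emph{The $\overline\partial$-Cauchy problem and nonexistence of Lipschitz Levi-flat hypersurfaces in $\CP^n$ with $n\geq3$}, Math. Z. \textbf{256} (2007), 175--192.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ., vol. 59, 2012.

\bibitem{DF1} K. Diederich and J. E. Forn{\ae}ss, \emph{Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

\bibitem{DF2} K. Diederich and J. E. Forn{\ae}ss, \emph{Pseudoconvex domains: existence of Stein neighborhoods}, Duke Math. J. \textbf{44} (1977), 641--662.

\bibitem{DF3} K. Diederich and J. E. Forn{\ae}ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. \textbf{107} (1978), 371--384.

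\bibitem{DO} K. Diederich and T. Ohsawa, \emph{On pseudoconvex domains in $\mathbf P^n$}, Tokyo J. Math. \textbf{21} (1998), 353--358.

\bibitem{DG} F. Docquier and H. Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. \textbf{140} (1960), 94--123.

\bibitem{Elencwajg} G. Elencwajg, \emph{Pseudo-convexit\'e locale dans les vari\'et\'es k\"ahl\'eriennes}, Ann. Inst. Fourier \textbf{25} (1975), 295--314.

\bibitem{Eliashberg} Y. Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. \textbf{1} (1990), 29--46.

\bibitem{FK} F. Forstneri\v{c} and J. Kozak, \emph{Strongly pseudoconvex handlebodies}, J. Korean Math. Soc. \textbf{40} (2003), 727--745.

\bibitem{Fujita} R. Fujita, \emph{Domaines sans point critique int\'erieur sur l'espace projectif complexe}, J. Math. Soc. Japan \textbf{15} (1963), 443--473.

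\bibitem{HW} L. H\"ormander and J. Wermer, \emph{Uniform approximation on compact sets in $\C^n$}, Math. Scand. \textbf{23} (1968), 5--21.

\bibitem{JP} M. Jarnicki and P. Pflug, \emph{Extension of holomorphic functions}, de Gruyter Exp. Math., vol. 34, 2000.

\bibitem{Kohn} J. J. Kohn, \emph{Global regularity for $\overline\partial$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

\bibitem{Nemirovski} S. Nemirovski, \emph{Complex analysis and differential topology on complex surfaces}, Russian Math. Surveys \textbf{54} (1999), 729--752.

\bibitem{Ohsawa} T. Ohsawa, \emph{A Stein domain with smooth boundary which has a product structure}, Publ. Res. Inst. Math. Sci. \textbf{18} (1982), 1185--1186.

\bibitem{OS} T. Ohsawa and N. Sibony, \emph{Bounded p.s.h. functions and pseudoconvexity in K\"ahler manifold}, Nagoya Math. J. \textbf{149} (1998), 1--8.

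\bibitem{Preda} O. Preda, \emph{Stein neighborhood bases for complex--totally real unions}, arXiv:2609.10191.

\bibitem{Richberg} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. \textbf{175} (1968), 257--286.

\bibitem{SS} R. Shafikov and A. Sukhov, \emph{Polynomially convex hulls of singular real manifolds}, Trans. Amer. Math. Soc. \textbf{368} (2016), 2469--2496; arXiv:1302.5613.

\bibitem{Shaw} M.-C. Shaw, \emph{$L^2$-Sobolev theory for $\overline\partial$ on domains in $\CP^n$}, arXiv:2507.19355.

\bibitem{Sibony} N. Sibony, \emph{Pseudoconvex domains with smooth boundary in projective spaces}, arXiv:2004.14694.

\bibitem{Stout} E. L. Stout, \emph{Polynomial convexity}, Progr. Math., vol. 261, Birkh\"auser, 2007.

\bibitem{Takeuchi} A. Takeuchi, \emph{Domaines pseudoconvexes infinis et la m\'etrique riemannienne dans un espace projectif}, J. Math. Soc. Japan \textbf{16} (1964), 159--181.

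\bibitem{Vajaitu} V. V\^aj\^aitu, \emph{On locally hyperconvex morphisms}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{322} (1996), 823--828.

\bibitem{Weinstock} B. M. Weinstock, \emph{On the polynomial convexity of the union of two maximal totally real subspaces of $\C^n$}, Math. Ann. \textbf{282} (1988), 131--138.

\end{thebibliography}

\end{document}
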